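\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Twisted group algebras and planar counting]{Twisted group algebras and the failure of dichotomy for planar counting problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, under standard hypotheses, the dichotomy theorem for counting constraint satisfaction problems has no planar analogue. For any $L\in\mathrm{UP}$ we construct finitely many constraints, with values $0,\pm1$ on a domain of size $8$, whose planar partition function decides $L$ and is computable with one query to $\mathrm{UP}$. This gives a problem which is neither in $\mathrm{FP}$ nor $\#\mathrm P$-hard, unless $\mathrm P=\mathrm{UP}$ or the polynomial hierarchy collapses. The upper bound comes from a $2$-cocycle twist. By the same method, we show that planar tractability of unweighted constraints on a domain of size $14$ is undecidable, unless $\#\mathrm P\subset\mathrm{FP}$.
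\end{abstract}

\maketitle

\section*{Introduction}

A counting constraint satisfaction problem is specified by a finite domain $D$ and a language $\Gamma$, that is, a finite set of functions $f:D^m\to\mathbb C$ with algebraic values. An instance $I$ applies functions from $\Gamma$ to tuples of variables. The problem is to compute $Z(I)$, the sum over all assignments of the product of these functions. Two classification results stand out:

\begin{enumerate}
\item On arbitrary instances there is a dichotomy: $Z$ is either in $\mathrm{FP}$ or $\#\mathrm P$-hard. This is due to Bulatov \cite{bul} for relations, and to Cai and Chen \cite{cch} in general. For relations the criterion is decidable, by Dyer and Richerby \cite{dri}.

\item On planar instances there are further tractable cases, coming from Valiant's holographic algorithms with matchgates \cite{val}. For $|D|=2$, Cai and Fu \cite{cfu}, extending \cite{clx}, \cite{gwi}, proved that these are the only new cases, and that the dichotomy persists.
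\end{enumerate}

Whether (2) extends to all finite domains has remained open, to our knowledge. Cai and Maran proved that it does for a single real symmetric matrix of size $3$ or $4$, see \cite{cm1}, \cite{cm2}. Cai, Maran and Young \cite{cmy} obtained a dichotomy for a large class of nonnegative symmetric matrices. They also showed that the existence of the gadgets needed by their method is undecidable, which limits the method but does not rule out a classification. In the wider Holant framework, planar algorithms other than matchgates were found in \cite{cfgw}, again as part of a dichotomy. Non-dichotomy theorems are known for infinite domains, and for classes of instances designed for the purpose \cite{bgr}.

We answer the question in the negative. Recall that $\mathrm{UP}$ consists of the $\mathrm{NP}$ problems having at most one witness per input, integer factoring being the usual example. For each $L\in\mathrm{UP}$ we find a language on $8$ elements whose planar partition function satisfies:
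$$L\in\mathrm P^{Z},\qquad Z\in\mathrm{FP}^{\mathrm{UP}}$$

For factoring, this problem is therefore intermediate, unless factoring is easy or the polynomial hierarchy collapses. The language uses signs. For relations we do not decide whether a planar dichotomy holds, but we prove that there is no effective one.

The idea comes from the paper of Banica, Bichon and Curran \cite{bbc}, see also \cite{behy}. There a group algebra is twisted by a $2$-cocycle $\sigma$. The monomials get multiplied by factors
$$\Omega(g_1,\ldots,g_m)=\prod_{k=1}^{m-1}\sigma(g_1\ldots g_k,g_{k+1})$$
while the integrals over the quantum automorphism group are preserved. Planar partition functions are preserved as well. This fact is familiar in the theory of quantum isomorphisms \cite{ats}, \cite{mrv}, \cite{mro}, \cite{cyo}.

Our use of it is to twist the \emph{square} of the partition function. Up to a known factor, $Z(I)^2$ counts pairs of solutions. We construct cocycles which multiply a pair by $q^n$, where $|q|=1$ is arbitrary, and $n$ counts certain places where the two solutions differ. Since the twist changes nothing, $n=0$. Thus a planar instance has essentially at most one solution, although finding it can be hard. The group carrying the cocycles is of the type introduced by Sapir, Birget and Rips \cite{sbr}. We borrow from them the machines working in free groups, the relator made of many copies of a configuration, and the use of a counter for testing positivity.

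Section 1 contains the twisting argument. The cocycles are constructed in 2, and the machine that we need in 3. In 4 we prove the main theorem, and in 5 we treat relations. We end in 6 with some questions.

\section{The twisting argument}

A planar instance is a finite bipartite multigraph drawn on the oriented sphere, whose vertices are the variables and the constraints. As in \cite{cfu}, the arguments of a constraint are read counterclockwise, starting from a marked edge. Theorems 4.4 and 5.1 also cover the convention where both directions are allowed. Hardness refers to polynomial time Turing reductions.

Let $A_1,\ldots,A_n$ be finite abelian subgroups of a group $G$, and let $D$ be the disjoint union of their duals, so that $C(D)=\oplus_i\mathbb C[A_i]$. A relation $g_1\ldots g_m=1$ between elements of these subgroups gives a constraint $e_{g_1}\otimes\ldots\otimes e_{g_m}$. Twisting by a cocycle which is trivial on each $A_i$ leaves $D$ unchanged, and multiplies this constraint by $\Omega(g_1,\ldots,g_m)$.

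We will handle cocycles through central extensions $E\to G$, so that $\Omega$ becomes the product of the lifts of the $g_i$. The invariance under twisting then takes the following well-known form.

\begin{proposition}
Consider a finite graph on the sphere, whose oriented edges are labelled by elements of a group $E$, opposite orientations having inverse labels. Assume that at each vertex $v$ the counterclockwise product $\Omega(v)$ of the outgoing labels is central. Then $\prod_v\Omega(v)=1$.
\end{proposition}

\begin{proof}
We may assume that the graph is connected. If an edge labelled $g$ joins distinct vertices, with products $\alpha g$ and $g^{-1}\beta$, then contracting it gives a vertex with product $\alpha\beta$. So we may assume that there is only one vertex. Its loops do not cross, hence their labels cancel.
\end{proof}

Our domain is $D=\{a,b,c_0,c_1\}\times\{\pm1\}$, corresponding to four copies of $\mathbb Z_2$. For a word $W$ of length $m$ in $a,b,c_0,c_1$, let $e_W:D^m\to\{0,\pm1\}$ be the product of the $m$ signs if the $m$ letters spell $W$, and $0$ otherwise.

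We first explain how to encode an arbitrary group with these letters. A \emph{template} with $k$ bits is a word $W$ in $a,b,c,y_1,\ldots,y_k$ in which every $y_j$ occurs. For $\varepsilon\in\mathbb Z_2^k$ we let $W[\varepsilon]$ be the word obtained by substituting $c\to c_1$ and $y_j\to c_{\varepsilon_j}$.

A \emph{frame} in a group $E$ consists of two involutions $a,b$ and a morphism $\eta:\mathbb Z_2^2\to E$. Here and below, an involution may be trivial. Given a frame, we let $W(\varepsilon,\varepsilon')\in E$ be the element obtained by substituting $c\to\eta(1,1)$ and $y_j\to\eta(\varepsilon_j,\varepsilon_j')$. Reversing $W$ inverts this element.

\begin{lemma}
Given $k_1,\ldots,k_n\geq0$, there are templates $W_i$ with $k_i$ bits having the following property. For any group $E$, any central $z\in E$, and any maps $\gamma_i:\mathbb Z_2^{k_i}\times\mathbb Z_2^{k_i}\to E$, there is a group containing $E$, with $z$ still central, and a frame in it such that $W_i(\varepsilon,\varepsilon')=\gamma_i(\varepsilon,\varepsilon')$ for all $i,\varepsilon,\varepsilon'$.
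\end{lemma}

\begin{proof}
We adapt the method of \cite{nne}. We enlarge $E$ several times, by embedding it diagonally into $E^\Lambda\rtimes\mathrm{Sym}(\Lambda)$ for a suitable set $\Lambda$. This keeps $z$ central.

First take $\Lambda=\mathbb Z$, with shift $\tau$. For $\gamma\in E$ and $\hat\gamma=(\gamma^n)_n$ we have $\gamma=[\hat\gamma,\tau]=\hat\gamma\tau\hat\gamma^{-1}\tau^{-1}$. Since $\tau$ is a product of two involutions, $\gamma$ becomes a product of four.

Next, fix $i$ and take $\Lambda=\mathbb Z_2^{k_i}\times\mathbb Z_2^{k_i}$, with translations $T_\lambda$. Let $\Phi=(\widehat{\gamma_i(\lambda)})_\lambda$, and let $\tau_0$ have coordinate $\tau$ at $0$, and $1$ elsewhere. Then:
$$\gamma_i(\lambda)=\prod_{\mu\in\Lambda}T_\mu[T_\lambda\Phi T_\lambda,\tau_0]T_\mu$$

For $\lambda=(\varepsilon,\varepsilon')$, the translation $T_\lambda$ is a product of $k_i$ factors, the $j$-th being the image of $(\varepsilon_j,\varepsilon_j')$ under a morphism defined on $\mathbb Z_2^2$. The elements $T_\mu,\Phi^{\pm1},\tau_0^{\pm1}$ do not depend on $\lambda$, and we write each as a product of four involutions. Doing this for all $i$, we obtain morphisms $\eta_1,\ldots,\eta_N:\mathbb Z_2^2\to E$, and expressions of the $\gamma_i(\varepsilon,\varepsilon')$ as products of factors $\eta_l(1,1)$ and $\eta_l(\varepsilon_j,\varepsilon_j')$. The shape of these expressions depends only on $k_1,\ldots,k_n$.

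It remains to obtain all the $\eta_l$ from one frame. With $|\Lambda|=2$, and $s$ the transposition, we have $\eta_l(\omega)=(\eta_l'(\omega)s)^2$, where $\eta_l'=(\eta_l,1)$. Finally take $\Lambda=\mathbb Z_M$ with $M=2^{N+1}$, and let $a,b$ be reflections whose product is the shift. The points $p_l=2^l-1$, with $0\leq l\leq N$, have distinct nonzero differences. Let $\eta(\omega)$ have coordinate $s^{\omega_1}$ at $0$, coordinate $\eta_l'(\omega)$ at $p_l$ for $l\geq1$, and $1$ elsewhere. For $l\geq1$ the sets $\{p_j\}_j$ and $\{p_j-p_l\}_j$ meet only at $0$, so
$$\big((ba)^{p_l}\eta(\omega)(ab)^{p_l}\eta(1,1)\big)^2$$
has coordinate $\eta_l(\omega)$ at $0$, and $1$ elsewhere. The product of its $M$ conjugates by the powers of $ab$ is $\eta_l(\omega)$, and we substitute this into the above expressions.
\end{proof}

\begin{definition}
A tagged presentation consists of finitely many symbols $\ell$, each with a set of tags $\mathbb Z_2^{k_\ell}$, and finitely many schemes. A scheme is a nonempty word $\rho=\ell_1^{\pm1}\ldots\ell_m^{\pm1}$, together with a set $T_\rho$ of allowed tuples of tags for its $m$ positions. It is called plain if $T_\rho$ is defined by equalities between some of these tags.
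\end{definition}

Choose templates $W_\ell$ as in Lemma 1.2. For $t\in T_\rho$, let $W_\rho[t]$ be the concatenation of the words $W_{\ell_j}[t_j]$, those with exponent $-1$ being reversed. The language of the presentation consists of the functions:
$$f_\rho=\sum_{t\in T_\rho}e_{W_\rho[t]}$$

The map $t\to W_\rho[t]$ is injective, so these functions take values in $\{0,\pm1\}$.

\begin{theorem}
Assume that there are a group $E$, a central element $z$ of infinite order, and elements $\ell(\varepsilon,\varepsilon')\in E$, such that for each scheme $\rho$ and all $t,t'\in T_\rho$ we have
$$\ell_1(t_1,t_1')^{\pm1}\ldots\ell_m(t_m,t_m')^{\pm1}=z^{n(\rho,t,t')}$$
with $n(\rho,t,t')\geq0$, and $n(\rho,t,t')>0$ whenever $\rho$ is not plain and $t\neq t'$. Then on planar instances $Z(I)=2^{e(I)}N(I)$, where $e\in\mathrm{FP}$, and $N$ is the indicator function of a set in $\mathrm{UP}$.
\end{theorem}

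\begin{proof}
An isolated variable contributes a factor $8$, so assume that there is none. Each argument of $f_\rho$ has a definite type $a$, $b$ or $c$, the last one meaning $c_0$ or $c_1$. If a variable has odd degree, or is used with two different types, then $Z(I)=0$.

Otherwise, call \emph{labelling} an assignment of letters to the variables such that each constraint $f_\rho$ reads some $W_\rho[t]$. Summing over the signs shows that $Z(I)$ is the number of labellings, multiplied by $2$ for each variable.

Consider two labellings, and the frame given by Lemma 1.2 for the maps $\ell(\cdot,\cdot)$. Give to each edge the label $a$, $b$ or $\eta(\varepsilon,\varepsilon')$, according to the two letters of its variable. The product around a variable is $1$, its degree being even. The product around a constraint is $z^{n(\rho,t,t')}$. By Proposition 1.1 these exponents add up to $0$, so they all vanish. Thus the two labellings agree on every constraint which is not plain.

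A plain constraint only requires some variables of type $c$ to have equal letters, and some to have the letter $c_1$. Partition the variables of type $c$ into the classes generated by these equalities. Call a class free if none of its members is required to be $c_1$, or occurs in a constraint which is not plain. Each free class contributes a factor $2$. The number $N(I)$ of valid assignments to the other classes is at most $1$, by the above, and such an assignment can be checked in polynomial time.
\end{proof}

\section{Machines and cocycles}

We use a variant of the machines in \cite{sbr}. There are finitely many states, and $n$ registers. The $j$-th register holds an element of a free group $F_j$, with a fixed finite basis. A word is positive if it involves no inverses of basis elements. The configuration $s=(p;t_1,\ldots,t_n)$ is identified with the word
$$s=q_0^pt_1q_1^p\ldots t_nq_n^p$$
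in the free group $F$ on the disjoint union of these bases and of new letters $q_j^p$.

A rule $\theta$ changes the state from $p$ to $p'$, and acts on each register by:
$$\alpha_j\iota_j(t_j)\beta_j\to\alpha_j'\iota_j'(t_j)\beta_j'$$

Here $\alpha_j,\beta_j,\alpha_j',\beta_j'$ are fixed positive words. The variable $t_j$ is either absent from both sides, or ranges over $F_j$. Each of $\iota_j,\iota_j'$ is the identity or, when $F_j=\mathbb Z$, possibly the doubling map. The \emph{blocks} of $\theta$ are the following pairs $(\xi,\xi')$:
\begin{enumerate}
\item The state blocks $(\beta_jq_j^p\alpha_{j+1},\beta_j'q_j^{p'}\alpha_{j+1}')$ for $0\leq j\leq n$, undefined factors being omitted.
\item The letter blocks $(\iota_j(x),\iota_j'(x))$, for $x$ in the basis of $F_j$, whenever $t_j$ is present.
\end{enumerate}

Replacing the letters $q_j^p$ by $\beta_jq_j^p\alpha_{j+1}$ gives another basis of $F$. In this basis we see that the words $\xi$ freely generate a subgroup $A_\theta$, and that a configuration lies in $A_\theta$ exactly when $\theta$ applies to it. The same holds for the words $\xi'$, their subgroup $A_\theta'$, and the inverse rule. So $\xi\to\xi'$ defines an isomorphism $A_\theta\simeq A_\theta'$ extending the rule.

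Let $P=F^{(1)}*\ldots*F^{(12)}$ be the free product of $12$ copies of $F$. For a subgroup $A\subset F$ and a configuration $s$, we put:
$$P_A=A^{(1)}*\ldots*A^{(12)},\qquad R(s)=s^{(1)}\ldots s^{(12)}$$

We need two classical facts, see \cite[Chapters III and V]{lsc}. Consider cyclically reduced relators in a free group $P$ satisfying the condition $C'(1/6)$, none being a proper power, and no two being conjugate up to inversion. Let $N$ be their normal closure. By Greendlinger's lemma, a nontrivial reduced word in $N$ contains more than half of a cyclic shift of a relator or of its inverse. By asphericity, $N/[N,N]$ is the free $\mathbb Z[P/N]$-module on the relators.

\begin{lemma}
Let $S$ be a set of configurations, and $N\subset P$ the normal closure of $R(S)$.
\begin{enumerate}
\item $N/[P,N]$ is free abelian, with basis $R(S)$.
\item For any subgroup $A\subset F$, the group $N\cap P_A$ is the normal closure of $R(S\cap A)$ in $P_A$.
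\end{enumerate}
\end{lemma}

\begin{proof}
A subword of length $2|s|$ of the cyclic word $R(s)^{\pm1}$ contains a whole factor $(s^{(i)})^{\pm1}$. This factor is delimited by letters $q_0^p,q_n^p$, so it determines $s$, the sign, and its own position. Pieces of $R(s)$ are therefore shorter than $2|s|=|R(s)|/6$, and the above facts apply. Taking coinvariants gives (1).

Let $W\in N\cap P_A$ be nontrivial and reduced. It contains more than half of a cyclic shift of some $R(s)^{\pm1}$, and in particular three consecutive factors. The middle one is a syllable of $W$ in the free product, so $s\in A$. Insert, just before this syllable, the inverse of the cyclic shift of $R(s)^{\pm1}$ which begins with it. This multiplies $W$ by a $P_A$-conjugate of $R(s)^{\mp1}$ and, after reduction, shortens it. So (2) follows by induction.
\end{proof}

\begin{proposition}
Let $S$ be a set of configurations stable under the rules and their inverses. Let $\psi:S\to\mathbb Z$ be such that each rule $\theta$ increases $\psi$ by a constant $\nu_\theta$. Then there are a group $E$, a central element $z$ of infinite order, a morphism $P\to E$, and elements $\theta\in E$, such that $R(s)=1$ in $E$ whenever $\psi(s)=0$, and:
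$$\xi^{(i)}\theta(\xi'^{(i)})^{-1}\theta^{-1}=\begin{cases}z^{\nu_\theta}&\text{for the state blocks of }\theta\\1&\text{for the letter blocks of }\theta\end{cases}$$
\end{proposition}

\begin{proof}
Put $\kappa=12(n+1)$. By Lemma 2.1 (1) there is a morphism $\Psi:N\to\mathbb Z$, invariant under conjugation by $P$, with $\Psi(R(s))=\kappa\psi(s)$. Thus $z$ has infinite order in:
$$Q=(P\times\langle z\rangle)/\{Wz^{\Psi(W)}\,|\,W\in N\}$$

By Lemma 2.1 (2), the kernel of $P_A\times\langle z\rangle\to Q$ is normally generated by the elements $R(s)z^{\kappa\psi(s)}$ with $s\in S\cap A$.

Now consider the isomorphism $P_{A_\theta}\times\langle z\rangle\simeq P_{A_\theta'}\times\langle z\rangle$ which fixes $z$, and sends $\xi^{(i)}$ to $\xi'^{(i)}z^{\nu_\theta}$ for state blocks, and to $\xi'^{(i)}$ for letter blocks. If $\theta$ takes $s$ to $s'$, it sends $R(s)z^{\kappa\psi(s)}$ to $R(s')z^{\kappa\psi(s')}$. Since $\theta$ maps $S\cap A_\theta$ onto $S\cap A_\theta'$, it induces an isomorphism between two subgroups of $Q$, fixing $z$.

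We let $E$ be the HNN extension of $Q$ along all these isomorphisms, with stable letters $\theta$. It contains $Q$, and $z$ is central in it.
\end{proof}

\section{Positive words}

Proposition 2.2 forces us to allow inverse rules and negative letters. In this section we construct a machine which nevertheless accepts only positive words.

Let $X,C_1,C_2$ be finite alphabets. Let $g,h:F(X)\to F(C_1)\times F(C_2)$ be morphisms sending letters to pairs of positive words, and let $r_{in},r_{out}$ be two such pairs. A \emph{solution} is a nonempty positive word $w$ in $X$ such that:
$$g(w)r_{out}=r_{in}h(w)$$

The machine has six registers, namely $u,v\in F(X)$, a counter $m\in\mathbb Z$, a word $d\in F(\delta_0,\delta_1)$, and a pair $r\in F(C_1)\times F(C_2)$. We write $\emptyset$ for the empty word. For $x\in X$ and $i\in\{0,1\}$, the rules are:
\begin{align}
(p_0;u,xv,m+1,\emptyset,r)&\to(p_0;ux,v,m,\emptyset,r)\tag{R1}\\
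(p_0;u,\emptyset,0,\emptyset,g(x)r)&\to(p_1;ux,\emptyset,0,\emptyset,rh(x))\tag{R2}\\
(p_1;ux,\emptyset,0,\emptyset,r)&\to(p_3;u,x,1,\emptyset,r)\tag{R3}\\
(p_3;ux,v,m,\emptyset,r)&\to(p_2;u,xv,m+1,\emptyset,r)\tag{R4}\\
(p_2;u,v,2m+2+i,d,r)&\to(p_2;u,v,m+2,d\delta_i,r)\tag{R5}\\
(p_2;u,v,2,d,r)&\to(p_3;u,v,2,d,r)\tag{R6}\\
(p_3;u,v,m+2,d\delta_i,r)&\to(p_3;u,v,2m+2+i,d,r)\tag{R7}\\
(p_3;\emptyset,v,m,\emptyset,r)&\to(p_0;\emptyset,v,m,\emptyset,r)\tag{R8}
\end{align}

We add a second copy of (R3)--(R7), with new states $p_2',p_3'$ in place of $p_2,p_3$. The initial configuration is $s_0=(p_0;\emptyset,\emptyset,0,\emptyset,r_{in})$, and the accepting ones are those of the form $(p_3';\emptyset,v,m,\emptyset,r_{out})$.

The intended behaviour, on a word $w=x_1\ldots x_N$, is the following \emph{standard run}. For each $x_j$ in turn, apply (R2) and (R3). As long as $u$ is nonempty, apply (R4), then (R5) until the counter equals $2$, then (R6), then (R7) until $d$ is empty. Then apply (R8), and (R1) until $v$ is empty. For $j=N$ use the primed rules instead, and stop before (R8).

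Assume that $w$ is a solution, and that in both components we have, for all $j$:
\begin{equation}
|g(x_1\ldots x_j)|\leq|r_{in}h(x_1\ldots x_{j-1})|\tag{Q}
\end{equation}

Then the word on the left is a prefix of the word on the right. So the standard run is accepting, and the variables in its rules take only positive words, or nonnegative integers, as values. Its length, and the length of its configurations, are polynomial in $N$.

\begin{proposition}
If an accepting configuration is joined to $s_0$ by rules and inverse rules, then its register $v$ holds a solution.
\end{proposition}

\begin{proof}
Put $w=uv$, which is changed only by (R2) and its inverse. Let $\deg:F(X)\to\mathbb Z$ be the sum of the exponents. Let $d\to\lambda_d$ be the morphism to the affine group of $\mathbb Q$ given by $\lambda_{\delta_i}(m+2)=2m+2+i$. Every configuration joined to $s_0$, with counter $m$, satisfies:
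$$r=g(w)^{-1}r_{in}h(w),\qquad\lambda_d(m)=\deg v,\qquad m\geq2\iff\deg v\geq2$$

Indeed, the first two properties are preserved by each rule and its inverse. The third follows from the second when $d=\emptyset$, and is preserved by (R5)--(R7) and their inverses. So it is enough to show that $w$ is positive and nonempty at the end.

Call $w\neq\emptyset$ \emph{good} if all nonempty suffixes of its reduced form have positive degree. Consider a path starting with (R3), continuing with (R4)--(R7) and their inverses, and ending with $u=\emptyset$. Along it we have $\deg v\geq1$ in state $p_3$, and $\deg v\geq2$ in state $p_2$. This follows by induction, using the third property for the inverse of (R6). Now $v$ moves from $\emptyset$ to $w$, by left multiplications with letters and their inverses, so it visits all the suffixes of $w$. Hence $w$ is good. The same holds for the primed rules.

Let $K$ be the set of products of a nonempty positive word with an element of the subgroup generated by the $x^{-1}x'$, with $x,x'\in X$. We claim that a good element of $K\cup KX^{-1}$ is positive. Indeed, such an element is a positive word, followed by a word whose exponents alternate, starting with $+1$. Free reduction of the second word preserves this form, and no other cancellation is possible. If a negative letter remains, then the suffix starting at the last one has degree $\leq0$. This proves the claim.

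We show now that $w\in K$ whenever the state is $p_1$, and $wX\subset K$ whenever the state is $p_0$. This holds at $s_0$. It is preserved by (R2) and its inverse, because $wx'=(wx)(x^{-1}x')$. It is preserved by (R1) and its inverse, and by excursions through the other states which return to the state they left. The only other way of passing between $p_1$ and $p_0$ is a path as above followed by (R8), in either direction. In that case $w$ is good, hence positive by the claim, and both properties hold.

Finally, consider the last visit to $p_1$ before the accepting configuration. There $w\in K$, and the rest of the path shows that $w$ is good. So $w$ is positive.
\end{proof}

\section{Intermediate counting problems}

We begin with a version of the usual encoding of computations by Post's correspondence problem.

\begin{lemma}
For any $L\in\mathrm{UP}$ there are data as in section 3, with $X=\bar X\times\mathbb Z_2^k$ and $C_1=C_2=\mathbb Z_2^k$, such that:
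\begin{enumerate}
\item The lengths of the components of $g(x),h(x)$ depend only on the image of $x$ in $\bar X$.
\item Two solutions having the same image in $\bar X^*$ are equal.
\item From an input $\mathbf x$ one can compute in polynomial time a word $\bar w\in\bar X^*$ which lifts to a solution if and only if $\mathbf x\in L$. Its lifts all satisfy {\rm (Q)}, and $|g(w)r_{out}|=|r_{in}h(w)|$ in both components.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a deterministic one-tape polynomial time machine which, for each $\mathbf x$, accepts at most one string $\mathbf x*\mathbf y$, and accepts one exactly when $\mathbf x\in L$. We may assume that $|\mathbf y|$ is then a fixed polynomial in $|\mathbf x|$, that $\mathbf y$ is written in two special symbols, and that the head never moves left of its starting cell.

Write configurations as rows, with the state attached to the scanned symbol, and let halted configurations repeat. Each symbol at the next step is a function of a window of three symbols. A \emph{table} is a sequence of at least two rows of equal length, each with one head and followed by a separator. The first row is an initial configuration on some $\mathbf x*\mathbf y$, padded with blanks, each row is the successor of the previous one, and the last row is accepting.

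We encode a table by a word, recording at each position its window, or the separator, and whether its row is the first, the last, or neither. Let $g_2$ return the current symbol, and erase the first row. Let $h_2$ return the symbol at the next step, and erase the last row. In both cases separators count as symbols. The encodings of tables are then exactly the words in a certain regular language which satisfy $g_2(w)=h_2(w)$.

This regular language is prefix-free, so it has a deterministic automaton with one final state. We add to each letter a state of this automaton, let $g_1$ return this state, and let $h_1$ return the next one. With $r_{in}=(\text{initial state},\emptyset)$ and $r_{out}=(\text{final state},\emptyset)$, solutions correspond bijectively to tables.

The image of a letter in $\bar X$ consists of the kind of its row and, in the first row, of its current symbol, with the two special symbols identified. This gives (1). The image of a solution determines $\mathbf x$, hence $\mathbf y$, as well as the dimensions of the table, which gives (2). For (3) we take the word describing $\mathbf x$, the prescribed length of $\mathbf y$, and large enough polynomial dimensions.

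Finally, we pad $C_1,C_2$ and the fibers of $X\to\bar X$ to a common size $2^k$. On the new letters of $X$ we define $g,h$ with the required lengths, letting $g_1$ take a value which is neither the initial state nor a value of $h_1$. These letters occur in no solution.
\end{proof}

\begin{theorem}
For any $L\in\mathrm{UP}$ there is a finite set of $\{0,\pm1\}$-valued functions, on a domain of size $8$, such that on planar instances:
\begin{enumerate}
\item $Z(I)=2^{e(I)}N(I)$, with $e\in\mathrm{FP}$, and $N$ the indicator function of a set in $\mathrm{UP}$.
\item $L$ reduces in polynomial time, many-one, to deciding whether $Z(I)\neq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the machine of section 3, for the data in Lemma 4.1, and double it as follows. Add a copy $p^*$ of each state $p$, and write $s^*$ for the corresponding copy of a configuration $s$. For each rule $s\to s'$ add the mirror rule $s'^*\to s^*$. Add also a turning rule $s\to s^*$, defined on the accepting configurations. Consider the relators
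$$R(s_0)^{-1},\qquad R(s_0^*),\qquad\xi^{(i)}\theta(\xi'^{(i)})^{-1}\theta^{-1}$$
where $\theta$ is a rule, $(\xi,\xi')$ is one of its blocks, and $1\leq i\leq12$.

The letters of the registers $u,v,r$, and the rules depending on some $x\in X$, have a coordinate in $\mathbb Z_2^k$, which we regard as their tag. The other generators have tags in $\mathbb Z_2^0$. Forgetting the tags gives the symbols, and grouping together the relators which then coincide gives the schemes. By inspection, each scheme is plain, or has a single allowed tuple, or comes from a state block of (R2) or of its mirror. In this last case the tuple is determined by the tag of $\theta$. We take the language of this tagged presentation.

(1) Consider the new data $\bar X\times\mathbb Z_2^k\times\mathbb Z_2^k$ and $C_j\times C_j$, with $r_{in},r_{out}$ diagonal, and $g,h$ acting on the two tags separately. This makes sense by Lemma 4.1 (1). Form the doubled machine for these data. Its generators are our symbols equipped with two tags. Its relators are our schemes equipped with two allowed tuples.

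Let $S_0$ be the set of configurations of this machine joined to $s_0$ by the rules of section 3 and their inverses. Then $S=S_0\cup S_0^*$ is stable under all the rules and their inverses. Let $\varphi$ be the morphism to $\mathbb Z$ sending a letter to $1$ if its two tags differ, and to $0$ otherwise. For $s\in S_0$ put:
$$\psi(s)=\varphi(uv),\qquad\psi(s^*)=-\varphi(uv)$$

The rule (R2) and its mirror increase $\psi$ by $\varphi(x)$. The turning rule preserves $\psi$: by Proposition 3.1 the register $v$ then holds a pair of solutions with the same image in $\bar X^*$, so $\varphi(v)=0$ by Lemma 4.1 (2). The other rules preserve $uv$, hence $\psi$. Thus Proposition 2.2 applies, and produces a group satisfying the hypothesis of Theorem 1.4.

(2) Given $\mathbf x$, compute $\bar w$ and its standard run with the tags forgotten, which is possible by Lemma 4.1 (1), (3). Continue with the turning rule and the mirror run, so as to end at $s_0^*$.

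At a step $s\to s'$ using $\theta$, the positive words $s,s'$ factor as $\xi_1\ldots\xi_l$ and $\xi_1'\ldots\xi_l'$, where the $(\xi_j,\xi_j')$ are blocks of $\theta$. So the $12l$ corresponding polygons, glued along their $\theta$-edges, form an annulus with boundary words $R(s)$ and $R(s')$. Stack these annuli, and close the two ends with polygons reading $R(s_0)^{-1}$ and $R(s_0^*)$. We obtain a sphere of polynomial size, in which each face reads a scheme counterclockwise.

Place in each face the constraint of its scheme. Along each edge with symbol $\ell$, place $|W_\ell|$ variables, shared by the two adjacent faces. This is a planar instance $I$, whose variables have degree $2$. We have $Z(I)\neq0$ exactly when the edges can be tagged so that every face reads a relator.

If $\mathbf x\in L$, the standard run on the solution provides such tags. Conversely, given such tags, all the $\theta$-edges of an annulus have the same tag, so each annulus is an application of a rule. We obtain a run from $s_0$ to an accepting configuration, whose register $v$ lifts $\bar w$. By Proposition 3.1 this is a solution, so $\mathbf x\in L$.
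\end{proof}

\begin{theorem}
If $\mathrm P\neq\mathrm{UP}$, and the polynomial hierarchy does not collapse to $\mathrm P^{\mathrm{NP}}$, then some planar counting constraint satisfaction problem on $8$ elements is neither in $\mathrm{FP}$ nor $\#\mathrm P$-hard.
\end{theorem}

\begin{proof}
Apply Theorem 4.2 to some $L\in\mathrm{UP}\setminus\mathrm P$. Then $Z\notin\mathrm{FP}$. If $Z$ were $\#\mathrm P$-hard, Toda's inclusion $\mathrm{PH}\subset\mathrm P^{\#\mathrm P}$, from \cite{tod}, would give $\mathrm{PH}\subset\mathrm P^{\mathrm{UP}}\subset\mathrm P^{\mathrm{NP}}$.
\end{proof}

The conclusion does not depend on the orientation convention.

\begin{theorem}
Under the same hypotheses, there is such a problem on $17$ elements, with complex weights, whose language is closed under reversing the order of the arguments.
\end{theorem}

\begin{proof}
For each of the types $a,b,c$, add to $D$ the dual of a copy of $\mathbb Z_3=\langle\zeta\rangle$. In every constraint, surround each argument by two new ones, with factors $e_\zeta$ before it and $e_{\zeta^{-1}}$ after it, using the copy attached to its type. Then add all the reversed constraints. The reduction from $L$ still works, each new variable receiving $e_\zeta e_{\zeta^{-1}}$, and so contributing a factor $3$.

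In a general instance with $Z\neq0$, a variable used in a new position is used only with one copy of $\mathbb Z_3$, its exponents add up to $0$ modulo $3$, and it contributes a factor $3$. So for the upper bound it is enough to prove again that two labellings agree on the constraints which are not plain.

Let $E$ be the group containing the frame, and form $E\times E^{op}$, with the two copies of $z$ identified. For each of the finite groups $H=\langle a\rangle,\langle b\rangle,\eta(\mathbb Z_2^2)$, amalgamate this with $(H\wr\mathbb Z_3)\times\langle z\rangle$ over $H\times H^{op}\times\langle z\rangle$. We obtain a third copy $\gamma\to\tilde\gamma$ of $H$, and an element $\zeta$ of order $3$, with $\zeta\tilde\gamma\zeta^{-1}=\gamma$ and $\zeta^{-1}\tilde\gamma\zeta=\gamma^{op}$. Label the edges leaving the constraints by the elements $\tilde\gamma$ and $\zeta^{\pm1}$. A constraint and its reverse now both have product $z^{n(\rho,t,t')}$, and we conclude as in Theorem 1.4.
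\end{proof}

\section{The unweighted case}

We now consider relations, so that $Z$ counts satisfying assignments. We compare a system of parity equations with its twist, in the manner of \cite{ats}. Undecidability phenomena for such systems go back to Slofstra \cite{slo}. Here we only need Lemma 1.2, and the existence of a finitely presented group with unsolvable word problem \cite{lsc}.

We also use the following case of \cite{clx}: for an integer $\mu\geq2$, the partition function of the two-spin system with matrix $\left(\begin{smallmatrix}\mu&1\\1&1\end{smallmatrix}\right)$ is $\#\mathrm P$-hard on planar multigraphs.

\begin{theorem}
Let $G$ be a finitely presented group. From a word $w$ in its generators one can compute a finite set $\Gamma_w$ of relations on $14$ elements, closed under reversal, such that:
\begin{enumerate}
\item If $w\neq1$ in $G$, the planar counting problem for $\Gamma_w$ is in $\mathrm{FP}$.
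\item If $w=1$ in $G$, it is $\#\mathrm P$-hard.
\item On arbitrary instances, it is $\#\mathrm P$-hard in both cases.
\end{enumerate}
\end{theorem}

\begin{proof}
Replacing $G$ by $G*\langle y\rangle$ and $w$ by $[w,y]$, we may assume that $w$ is trivial or has infinite order. Add a generator $t$. Consider the relators of $G$, with charge $0$, the word $twt^{-1}w^{-1}$, with charge $1$, and their inverses, with the same charges. Rewrite them as words $\rho$ in $a,b,c$, using the templates with no bits from Lemma 1.2.

Let $Y=\{a,b,c\}\times\mathbb Z_2$. For $i\in\{0,1\}$, let $R_\rho^i$ consist of the tuples in $Y$ whose letters spell $\rho$, and whose bits add up to $i$ times the charge of $\rho$. For an instance $J$ built from the words $\rho$, let $h_i(J)$ be its number of solutions with the relations $R_\rho^i$. This number can be computed by Gaussian elimination.

The domain is $\{0,1\}\times(Y\sqcup\{*\})$. The relation $R_\rho$ requires all its arguments to have the same first coordinate $i$, and their second coordinates either to form a tuple in $R_\rho^i$, or to be all $*$. We add two binary relations: $B$ says that the first coordinates agree, and $B'$ says that both second coordinates are $*$, or neither is. This defines $\Gamma_w$.

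(1) Since $w$ has infinite order, we can form the HNN extension of $G\times\langle z\,|\,z^2\rangle$ in which $t$ commutes with $z$, and $twt^{-1}=wz$. By Lemma 1.2 there are involutions $a,b,c$ in a larger group, such that each $\rho$ equals $1$ or $z\neq1$, according to its charge.

We claim that $h_0(J)=h_1(J)$ for planar $J$. If some variable is used with two different letters, both numbers vanish. Otherwise we have two linear systems with the same matrix, the first being homogeneous. A linear dependence between the equations is a set of constraints using each variable an even number of times. By Proposition 1.1 its total charge is even. So the second system is solvable, which proves the claim.

Now take a planar instance for $\Gamma_w$, and let $J$ range over its connected components after deleting the constraints $B,B'$. In a solution each $J$ has a common first coordinate, and is starred or not. These two choices are constrained only by $B$ and $B'$ respectively, and $J$ has weight $1$ if starred and $h_0(J)$ otherwise. Thus
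$$Z=2^n\prod_{\mathcal C}\Big(1+\prod_{J\in\mathcal C}h_0(J)\Big)$$
where $n$ is the number of classes of components linked by $B$, and $\mathcal C$ runs over the classes linked by $B'$.

(2) Here $twt^{-1}w^{-1}$ bounds a van Kampen diagram over $G*\langle t\rangle$. Adding the outer face gives a sphere with exactly one face of charge $1$. Placing constraints and variables as in Theorem 4.2, we get a connected planar instance $J$ using each variable twice. Hence $h_1(J)=0$, whereas $h=h_0(J)\geq1$.

Given a planar multigraph with $n$ vertices, replace each edge by a path with constraints $B,B',B$, and attach a copy of $J$ at each of its two inner variables. As a function of the first coordinates $i,j$ of the endpoints, this gadget has weight $1+h_i(J)h_j(J)$. So $Z$ is $7^n$ times the above two-spin partition function, with $\mu=1+h^2$.

(3) A word of charge $1$ contains each of $a,b,c$ an even number of times. Identifying its arguments in pairs gives an instance with $h_1=0<h_0$, and we conclude as in (2).
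\end{proof}

\begin{theorem}
Unless $\#\mathrm P\subset\mathrm{FP}$, the finite sets of relations on $14$ elements whose planar counting problem is in $\mathrm{FP}$ do not form a recursively enumerable set.
\end{theorem}

\begin{proof}
If $G$ has unsolvable word problem, the words $w\neq1$ do not form a recursively enumerable set. So this follows from Theorem 5.1.
\end{proof}

In particular, under this hypothesis no algorithmically checkable kind of certificate accounts for all the planar algorithms. This includes holographic reductions to matchgates, with algebraic coefficients, combined with the algorithms for arbitrary instances. So the universality statement in \cite{cfu} also fails on large domains, even without weights.

\section{Concluding remarks}

The invariance of planar partition functions under twisting has given us both intermediate problems, and tractable problems which cannot be recognized. We leave the following questions open.

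\begin{enumerate}
\item Is there a planar dichotomy for relations? By Theorem 5.2 it could not be effective. The proof of Theorem 4.2 needs signs, for discarding the instances with variables of odd degree. The case of real languages closed under reversal is open as well.

\item What is the smallest domain on which the dichotomy fails? By \cite{cfu}, and under the hypotheses of Theorem 4.3, its size lies between $3$ and $8$.

\item Can the problem in Theorem 4.2 be made equivalent to $L$ itself? Our proof gives a set in $\mathrm{UP}$ to which $L$ reduces, but no reduction in the other direction.

\item What happens for a single symmetric matrix, as in \cite{cm1}, \cite{cm2}, \cite{cmy}? Our constraints have large arity, and we make essential use of the cyclic order of their arguments.
\end{enumerate}

\end{document}
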